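\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\inte}{\mathsf{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Confluent images of chainable continua are chainable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A continuum is chainable if it admits maps into an interval with arbitrarily small fibers. Monotone maps and open maps are known to preserve chainability. In 1971 Lelek asked whether all confluent maps do.

We answer this question affirmatively. The proof rests on a selection theorem: if $X$ is an atriodic tree-like continuum and a compact set $Z\subseteq X\times\R$ projects confluently onto $X$, then each neighborhood of $Z$ contains the graph of a continuous function through any given point of $Z$. We construct these functions locally on a Kripke frame and assemble them by a bisimulation expansion, a device also used for $\Pi_2$-rules in modal logic.
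\end{abstract}

{\small\noindent 2020 \textit{Mathematics Subject Classification.} 54F15, 54C10, 54C65, 03B45.}

\section{Introduction}\label{sec:intro}

Chainable continua are those that can be approximated by arcs. They include the $\sin(1/x)$-curve, the Knaster continua, and the pseudo-arc. Their continuous images need not be chainable, and it is a classical problem to find out which maps preserve chainability. Bing \cite{Bi51a} proved that monotone maps do, and Rosenholtz \cite{Ro74} proved the same for open maps. Both kinds of maps are \emph{confluent} in the sense of Charatonik \cite{Ch64}: every component of the preimage of a subcontinuum is mapped onto that subcontinuum.

In 1971 Lelek \cite{Le71} asked whether every confluent image of a chainable continuum is chainable. The closest general result is due to McLean \cite{Mc72}, who showed that such an image is tree-like. Together with a characterization of Bing \cite{Bi51a}, this settles the case in which the image is hereditarily decomposable. Beyond that case chainability is hard to recognize. For instance, it does not follow from having span zero \cite{Ho11}, although it does for hereditarily indecomposable continua \cite{HO16}. To our knowledge, Lelek's question has remained open.

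Here we give a positive answer, with no additional assumption on the map or on its image (Theorem~\ref{thm:main}). To see the difficulty, let $f\colon Y\to X$ be confluent and let $h\colon Y\to[0,1]$ have small fibers. The function $x\mapsto\min h(f^{-1}(x))$ then has small fibers too. It is continuous if $f$ is open, but in general it is only lower semicontinuous. We show that there is nevertheless a continuous function whose graph lies as close as we wish to $\{(f(y),h(y)):y\in Y\}$ (Theorem~\ref{thm:selection}).

This is a $\forall\exists$-statement, and our strategy for it has a parallel in the work of Bezhanishvili, Carai, Ghilardi, and Zhao \cite[Sec.~4]{BCGZ24} on $\Pi_2$-rules for modal compact Hausdorff spaces. They have to produce witnesses for $\forall\exists$-conditions in a setting without amalgamation. They do so by moving to Kripke frames and expanding a frame to a frame of pairs. A confluence condition makes the projection a p-morphism, and the witness is written down as a set of successors.

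Continua also lack amalgamation \cite[Sec.~3]{EGV16}, and similar devices appear in our proof. Our local witness is defined from the set of iterated successors of a point in a frame of pairs, whose relation is controlled by the confluence of $f$. The local witnesses in turn form a bisimulation expansion of the nerve of a cover of $X$. The main step is to show that the witness, which is at first discontinuous, is continuous on a suitably chosen boundary.

Section~\ref{sec:prelim} collects the facts we need about continua and frames. In Section~\ref{sec:sections} we restate the selection problem in terms of sheets and sections. Section~\ref{sec:cuts} introduces the frame of cuts and the witness defined on it. The selection theorem is proved in Section~\ref{sec:selection}, and in Section~\ref{sec:main} we deduce the solution of Lelek's problem and two consequences for the pseudo-arc.

\section{Preliminaries}\label{sec:prelim}

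This section fixes terminology and states the known results on which the proof depends.

\subsection{Continua and confluent maps}

A \emph{continuum} is a nonempty compact connected metric space, and a \emph{map} is a continuous function. A continuum is \emph{nondegenerate} if it has more than one point. We write $\cl(A)$, $\inte(A)$, and $\partial A$ for closure, interior, and boundary. The \emph{nerve} of a finite cover by nonempty sets is the graph whose vertices are the members of the cover, two distinct members being adjacent when they meet.

\begin{definition}
Let $X$ be a continuum.
\begin{enumerate}
\item $X$ is \emph{chainable} if for every $\varepsilon>0$ there is a map $X\to[0,1]$ whose fibers have diameter less than $\varepsilon$.
\item $X$ is \emph{tree-like} if for every $\varepsilon>0$ it has a finite cover by open sets of diameter less than $\varepsilon$ whose nerve is a tree.
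\item An \emph{exit} of a subcontinuum $L$ is a subcontinuum that meets both $L$ and $X\setminus L$. Two exits $H,H'$ of $L$ are \emph{independent} if $H\cap H'\subseteq L$.
\item $X$ is \emph{atriodic} if no subcontinuum has three pairwise independent exits.
\end{enumerate}
\end{definition}

The last item rephrases the usual definition, since a triod is precisely the union of a continuum and three pairwise independent exits of it. The following facts are standard. The first is the cut wire theorem and the second is a form of boundary bumping.

\begin{theorem}\textup{(see \cite{Bi51a,Na92})}\label{thm:standard}
\begin{enumerate}
\item Let $B,B'$ be closed subsets of a compact metric space $A$. If no component of $A$ meets both, then some clopen subset of $A$ contains $B$ and misses $B'$.
\item If $L$ is a proper subcontinuum of a continuum $H$, then every neighborhood of $L$ in $H$ contains a continuum that properly contains $L$.
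\item Subcontinua of a tree-like continuum are tree-like, and the intersection of any two of them is empty or connected.
\item Chainable continua are tree-like and atriodic.
\end{enumerate}
\end{theorem}

By (1), the union of the components of $A$ that meet a given closed set is closed. We use this fact and (3) without further mention.

\begin{lemma}\label{lem:helly}
Let $X$ be a tree-like continuum.
\begin{enumerate}
\item Three subcontinua of $X$ that meet pairwise have a common point.
\item If $H$ is an exit of $L$ and $N$ is a neighborhood of $L$, then $H\cap N$ contains an exit of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). If $K_1,K_2,K_3$ meet pairwise, then $K_1\cap(K_2\cup K_3)$ is connected. Hence the nonempty closed sets $K_1\cap K_2$ and $K_1\cap K_3$ meet.

(2). Apply Theorem~\ref{thm:standard}(2) to the proper subcontinuum $H\cap L$ of $H$.
\end{proof}

\begin{definition}
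A surjective map $f\colon Y\to X$ between compact metric spaces is \emph{confluent} if, for every subcontinuum $K$ of $X$, each component of $f^{-1}(K)$ is mapped onto $K$.
\end{definition}

\begin{theorem}\textup{\cite{Mc72}}\label{thm:mclean}
Every confluent image of a tree-like continuum is tree-like.
\end{theorem}

The next proposition is also known. We include the short argument.

\begin{proposition}\label{prop:atriodic}
Every confluent image of a chainable continuum is tree-like and atriodic.
\end{proposition}

\begin{proof}
Let $f\colon Y\to X$ be confluent with $Y$ chainable. Then $X$ is tree-like by Theorem~\ref{thm:mclean}. Suppose that $H_1,H_2,H_3$ are pairwise independent exits of a subcontinuum $L$ of $X$. Let $L'$ be a component of $f^{-1}(L)$, and let $H_i'$ be the component of $f^{-1}(L\cup H_i)$ containing $L'$. By confluence, $H_i'$ is an exit of $L'$. For $i\ne j$, the set $H_i'\cap H_j'$ is a continuum between $L'$ and $f^{-1}(L)$, so it equals $L'$. This is impossible because $Y$ is atriodic.
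\end{proof}

\subsection{Frames and bisimulation expansions}

We need only the basic vocabulary of relational semantics (see \cite{BRV01}).

\begin{definition}
A \emph{(Kripke) frame} is a set with a binary relation. A function $\varphi\colon(F,R)\to(F',R')$ is a \emph{p-morphism} if it preserves the relation and satisfies the \emph{back condition}: if $\varphi(w)\mathrel{R'}v'$, then $w\mathrel{R}v$ for some $v$ with $\varphi(v)=v'$. If $\varphi$ is also onto, we call $F$ a \emph{bisimulation expansion} of $F'$.
\end{definition}

Graphs are regarded as frames with a symmetric relation. The following observation is familiar from the unravelling of frames.

\begin{lemma}\label{lem:lift}
Let $\varphi$ be a p-morphism from a graph $F$ to a finite tree $F'$, and let $w\in F$. There is a relation preserving $\sigma\colon F'\to F$ such that $\varphi\circ\sigma$ is the identity and $\sigma(\varphi(w))=w$.
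\end{lemma}

\begin{proof}
Root $F'$ at $\varphi(w)$ and define $\sigma$ by induction on the distance from the root, applying the back condition to each edge from a parent to a child.
\end{proof}

\section{Sheets and sections}\label{sec:sections}

We now give the selection problem a discrete form. From here until Theorem~\ref{thm:selection} we fix
\begin{itemize}
\item a tree-like continuum $X$;
\item a compact set $Z\subseteq X\times\R$ whose projection $\pi\colon Z\to X$ is confluent;
\item an open set $O\subseteq X\times\R$ containing $Z$.
\end{itemize}
We put $Z_A=\pi^{-1}(A)$ for $A\subseteq X$, and $O_x=\{a\in\R:(x,a)\in O\}$ for $x\in X$. A compact interval contained in $O_x$ is contained in $O_y$ for all $y$ near $x$.

\begin{definition}
A \emph{sheet} at $x$ is a component of $O_x$. It is \emph{occupied} if it contains some $a$ with $(x,a)\in Z$. A \emph{selection} over $A\subseteq X$ assigns to each $x\in A$ a sheet $s(x)$ at $x$. It is a \emph{section} if for each $x\in A$ there is $a\in s(x)$ such that $a\in s(y)$ for all $y\in A$ near $x$.
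\end{definition}

For a section, the last condition then holds for every $a\in s(x)$. The sheets at $x$ are disjoint open intervals, so they are linearly ordered. At least one of them is occupied, and by compactness only finitely many are. For a section $s$ over $A$, let
\[
Z(s)=\{(x,a)\in Z_A: a\in s(x)\}.
\]
We say that sections $s_1,\dots,s_r$ \emph{cover} $Z_A$ if $Z_A\subseteq Z(s_1)\cup\dots\cup Z(s_r)$.

\begin{lemma}\label{lem:basic}
Let $s,s'$ be sections over $A$.
\begin{enumerate}
\item The set on which $s$ and $s'$ agree is open in $A$. The pointwise minimum and maximum of $s$ and $s'$ are sections.
\item $Z(s)$ is open in $Z_A$.
\item Let $A$ be closed, $p\in A$, and $a\in s(p)$. There is a map $g\colon A\to\R$ with $g(p)=a$ and $g(x)\in s(x)$ for all $x\in A$. Moreover, $s$ extends to a section over an open neighborhood of $A$.
\item If $A$ is closed and finitely many sections over an open neighborhood of $A$ cover $Z_A$, then they cover $Z_N$ for some neighborhood $N$ of $A$.
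\end{enumerate}
\end{lemma}

\begin{proof}
(1). If $s(x)=s'(x)$, then any $a\in s(x)$ lies in both $s(y)$ and $s'(y)$ for $y$ near $x$. If $s(x)<s'(x)$, take $a\in s(x)$ and $a'\in s'(x)$. For $y$ near $x$ we have $a\in s(y)$ and $a'\in s'(y)$, so $s(y)\le s'(y)$. Thus the minimum and the maximum coincide locally with $s$ or $s'$.

(2). Let $(x,a)\in Z(s)$, and let $I\subseteq s(x)$ be a compact interval with $a$ in its interior. Then $I\subseteq s(y)$ for all $y\in A$ near $x$.

(3). Cover $A$ by finitely many relatively open sets $G_i$ for which there are numbers $a_i$ with $a_i\in s(x)$ for all $x\in G_i$. We may assume that only $G_1$ contains $p$ and that $a_1=a$. For a subordinate partition of unity $(\lambda_i)$, put $g=\sum_i a_i\lambda_i$. Then $g(x)\in s(x)$ because sheets are convex. Extend $g$ continuously to $X$. On the open set $\{x:(x,g(x))\in O\}$, the sheets containing $g(x)$ form a section that extends $s$.

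(4). By (2), the points of $Z$ that are not covered form a compact set. Its projection is closed and misses $A$.
\end{proof}

Occupied sheets may appear abruptly in a limit. This does not happen where there are as few of them as possible.

\begin{lemma}\label{lem:regular}
Let $k$ be the least number of occupied sheets at a point of $X$, and let $U$ be the set of points with exactly $k$ occupied sheets. Then $U$ is open, and the selections $u_1<\dots<u_k$ listing the occupied sheets are sections over $U$.
\end{lemma}

\begin{proof}
Let $x\in U$ and choose $a_i\in u_i(x)$. For $y$ near $x$, let $s_i(y)$ be the sheet containing $a_i$. By Lemma~\ref{lem:basic}(4), all occupied sheets at points $y$ sufficiently near $x$ are among $s_1(y)\le\dots\le s_k(y)$. By the minimality of $k$, these sheets are distinct and occupied. So $y\in U$ and $u_i(y)=s_i(y)$.
\end{proof}

We keep the notation $U$ and $u_i$ from now on.

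\begin{definition}
A closed set $A\subseteq X$ is \emph{full} if every occupied sheet at a point of $A$ is the value at that point of some section over $A$.
\end{definition}

Our aim is to prove that $X$ is full if it is atriodic. Fullness spreads to neighborhoods in the following form.

\begin{lemma}\label{lem:pattern}
If $A$ is nonempty and full, then there are a closed neighborhood $N$ of $A$ and sections $t_1\le\dots\le t_r$ over $N$ that cover $Z_N$. In particular, every closed subset of $N$ is full.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(2) and compactness, finitely many sections $s_1,\dots,s_r$ over $A$ cover $Z_A$. By Lemma~\ref{lem:basic}(3),(4), they extend to a closed neighborhood $N$ so as to cover $Z_N$. Let $t_i(x)$ be the $i$-th term of the list $s_1(x),\dots,s_r(x)$ arranged in nondecreasing order. Then $t_i=\min_{|J|=i}\max_{j\in J}s_j$, which is a section by Lemma~\ref{lem:basic}(1).
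\end{proof}

\section{The frame of cuts}\label{sec:cuts}

A section may run through unoccupied sheets, and confluence gives no way of continuing it from there. In this section we use a Kripke frame to construct sections that are occupied on prescribed closed sets.

Fix a subcontinuum $W$ of $X$ and sections $t_1\le\dots\le t_r$ over $W$ that cover $Z_W$. Put $A_0=W$ and
\[
A_m=\{x\in W:t_m(x)<t_{m+1}(x)\}\qquad(1\le m<r).
\]
These sets are closed by Lemma~\ref{lem:basic}(1). For $0\le m<r$, a sheet $e$ at $x\in W$ is \emph{above $m$} if $e\ge t_{m+1}(x)$. If $x\in A_m$, then $t_i(x)$ is above $m$ exactly when $i>m$. Let $C_m(x)$ be the set of occupied sheets at $x$ that are above $m$. Thus $C_0(x)$ consists of all occupied sheets at $x$, and $C_m(x)$ decreases as $m$ increases.

\begin{definition}
A \emph{cut} is a pair $(K,m)$, where $0\le m<r$ and $K$ is a continuum contained in $A_m$. We call $K$ its \emph{support}. The \emph{frame of cuts} is the set of all cuts with the relation
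\[
(K,m)\mathrel{R}(K',m')\quad\text{iff}\quad C_m(x)\subseteq C_{m'}(x)\text{ for some }x\in K\cap K'.
\]
\end{definition}

The confluence of $\pi$ enters the construction only through the next lemma. It says that the choice of the point $x$ is immaterial.

\begin{lemma}\label{lem:confluence}
Let $(K,m)$ and $(K',m')$ be cuts.
\begin{enumerate}
\item If $C_m(x)\ne\varnothing$ for some $x\in K$, then this holds for all $x\in K$.
\item If $(K,m)\mathrel{R}(K',m')$, then $C_m(x)\subseteq C_{m'}(x)$ for all $x\in K\cap K'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z^m=\bigcup_{i>m}Z(t_i)$. If $M\subseteq A_m$ is a continuum, then the complement of $Z^m$ in $Z_M$ is $Z_M\cap\bigcup_{i\le m}Z(t_i)$. So $Z^m\cap Z_M$ is clopen in $Z_M$ by Lemma~\ref{lem:basic}(2). A nonempty clopen subset of $Z_M$ contains a component of $Z_M$, and hence projects onto $M$.

For (1), apply this to $Z^m\cap Z_K$. For (2), take $M=K\cap K'$. The clopen set $(Z^m\setminus Z^{m'})\cap Z_M$ does not project onto $M$, so it is empty.
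\end{proof}

The relation $R$ is reflexive. It is also transitive whenever the supports allow it.

\begin{lemma}\label{lem:shortcut}
If $\kappa_0\mathrel{R}\kappa_1\mathrel{R}\cdots\mathrel{R}\kappa_n$ and the supports of $\kappa_0$ and $\kappa_n$ meet, then $\kappa_0\mathrel{R}\kappa_n$.
\end{lemma}

\begin{proof}
We use induction on $n$, the cases $n\le1$ being clear. Let $n\ge2$ and write $\kappa_i=(K_i,m_i)$. The continua $K_0$, $K_n$, and $K_1\cup\dots\cup K_{n-1}$ meet pairwise. By Lemma~\ref{lem:helly}(1), there are $0<j<n$ and $x\in K_0\cap K_j\cap K_n$. The induction hypothesis gives $\kappa_0\mathrel{R}\kappa_j\mathrel{R}\kappa_n$. Hence $C_{m_0}(x)\subseteq C_{m_j}(x)\subseteq C_{m_n}(x)$ by Lemma~\ref{lem:confluence}(2).
\end{proof}

We can now write down the witness. Fix $p\in W$ and an occupied sheet $c$ at $p$. Let $m_c\ge0$ be least with $t_{m_c+1}(p)=c$. Then $(\{p\},m_c)$ is a cut.

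\begin{definition}\label{def:gamma}
Let $\Sigma$ be the set of cuts reachable from $(\{p\},m_c)$ in finitely many $R$-steps. For $x\in W$, put
\[
\mu(x)=\max\{m:(K,m)\in\Sigma\text{ for some }K\ni x\},\qquad
\gamma(x)=\min C_{\mu(x)}(x).
\]
\end{definition}

\begin{lemma}\label{lem:gamma}
\mbox{}\begin{enumerate}
\item $\gamma$ is a well-defined selection over $W$ with occupied values.
\item $\gamma(p)=c$.
\item For each cut $(K,m)$, the sheet $\gamma(x)$ is above $m$ either for all $x\in K$ or for none.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Since $(W,0)\in\Sigma$, the number $\mu(x)$ is defined. We have $c\in C_{m_c}(p)$. By Lemma~\ref{lem:confluence}(1) and induction on the number of steps, $C_m(x)\neq\varnothing$ whenever $(K,m)\in\Sigma$ and $x\in K$.

(2). Lemma~\ref{lem:shortcut} gives $C_{m_c}(p)\subseteq C_{\mu(p)}(p)$. The reverse inclusion holds because $m_c\le\mu(p)$. The least element of this set is $c$.

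(3). Suppose that $x\in K$ and $\gamma(x)$ is above $m$. Then $C_{\mu(x)}(x)\subseteq C_m(x)$, so $(K,m)$ is a successor of a member of $\Sigma$. Hence $(K,m)\in\Sigma$, and $\mu(y)\ge m$ for every $y\in K$.
\end{proof}

In general $\gamma$ is not a section. The following proposition takes us back from the frame to the topology: if $\gamma$ is a section on a closed set, then it can be corrected outside that set.

\begin{proposition}\label{prop:interpolation}
If $D\subseteq W$ is closed and $\gamma|_D$ is a section, then $\gamma|_D$ extends to a section over $W$.
\end{proposition}

\begin{proof}
For $1\le m<r$, let $D_m^+$ be the set of points of $D\cap A_m$ at which $\gamma$ is above $m$, and let $D_m^-=(D\cap A_m)\setminus D_m^+$. At each point $\gamma$ agrees with some $t_i$. By Lemma~\ref{lem:basic}(1), both sets are therefore open in $D\cap A_m$, and so both are closed.

By induction on $m\ge1$, let $B_m$ be the union of the components of $A_m$ that meet $D_m^-\cup B_1\cup\dots\cup B_{m-1}$. Each $B_m$ is closed. By Lemma~\ref{lem:gamma}(3) and induction, $\gamma$ is not above $m$ at any point of $B_m$. In particular, $B_m\cap D_m^+=\varnothing$.

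By downward induction on $m\geq 1$, we choose clopen subsets $S_m$ of $A_m$ such that
\begin{equation}\label{eq:S}
S_m\cap B_m=\varnothing\qquad\text{and}\qquad D_m^+\cup\bigcup_{n>m}(S_n\cap A_m)\subseteq S_m.
\end{equation}
This is possible for the following reason. If $n>m$, then $B_m\cap A_n\subseteq B_n$, so $S_n$ misses $B_m$. Thus the closed set that $S_m$ must contain misses $B_m$. Since $B_m$ is a closed union of components of $A_m$, Theorem~\ref{thm:standard}(1) applies.

Put $S_0=W$, and define
\[
j(x)=\max\{m:x\in S_m\},\qquad s(x)=t_{j(x)+1}(x).
\]
We check that $s$ is a section. Given $x\in W$, take a neighborhood of $x$ in $W$ that misses all those closed sets $S_m$ and $A_m\setminus S_m$ that do not contain $x$. Let $y$ be in this neighborhood. Then $j(y)\le j(x)$. If we had $y\in A_m$ for some $m$ with $j(y)<m\le j(x)$, then $y$, and hence $x$, would lie in $A_m\setminus S_m$. This contradicts $x\in S_{j(x)}$ and \eqref{eq:S}. Therefore $s(y)=t_{j(x)+1}(y)$, and $s$ coincides with a section near $x$.

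Finally, let $x\in D$, and let $j\ge 0$ be least with $\gamma(x)=t_{j+1}(x)$. Then $j=0$ or $x\in D_j^+$, so $x\in S_j$. If $m>j$ and $x\in A_m$, then $x\in D_m^-\subseteq B_m$, so $x\notin S_m$. Thus $j(x)=j$ and $s(x)=\gamma(x)$.
\end{proof}

It remains to find sets on which $\gamma$ is a section. They are supplied by small exits. Let $L$ be a subcontinuum of $W$ containing $p$.

\begin{definition}
An exit $H\subseteq W$ of $L$ is \emph{uniform} if, for each $m$, either $H\subseteq A_m$ or $H\cap A_m$ contains no exit of $L$.
\end{definition}

\begin{proposition}\label{prop:exit}
\mbox{}\begin{enumerate}
\item Every exit of $L$ contained in $W$ contains a uniform exit.
\item If $H$ is a uniform exit of $L$, then the restriction of $\gamma$ to $(H\setminus L)\cap U$ is a section.
\end{enumerate}
\end{proposition}

\begin{proof}
(1). For $m=1,\dots,r-1$ in turn, replace the current exit $H$ by an exit contained in $H\cap A_m$ if there is one. The resulting exit is uniform.

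(2). We have $(H,0)\in\Sigma$. Let $m^*$ be the largest $m$ such that $(H,m)$ is a cut in $\Sigma$. We claim that
\begin{equation}\label{eq:exit}
\gamma(x)=\min C_{m^*}(x)\qquad\text{for all }x\in H\setminus L.
\end{equation}
Given such an $x$, choose a path
\[
(\{p\},m_c)=(K_0,m_0)\mathrel{R}\cdots\mathrel{R}(K_n,m_n)
\]
with $x\in K_n$ and $m_n=\mu(x)$. Let $P=K_0\cup\dots\cup K_n$. The continua $P,H,L$ meet pairwise, so the continuum $P\cap H$ meets $L$ by Lemma~\ref{lem:helly}(1). It also contains $x\notin L$. Hence some $K_i\cap H$ meets both $L$ and $X\setminus L$. Otherwise the sets $K_i\cap H$ contained in $L$ and those disjoint from $L$ would disconnect $P\cap H$.

For this $i$, the continuum $K_i\cap H$ is an exit of $L$ contained in $H\cap A_{m_i}$. By uniformity, $H\subseteq A_{m_i}$. So $(H,m_i)$ is a cut, and it is related to $(K_i,m_i)$ in both directions. It follows that $(H,m_i)\in\Sigma$, whence $m_i\le m^*$. It also follows that there is a path from $(H,m_i)$ to $(K_n,m_n)$. As $x\in H\cap K_n$, Lemma~\ref{lem:shortcut} gives $(H,m_i)\mathrel{R}(K_n,m_n)$. Using Lemma~\ref{lem:confluence}(2) and $m^*\le\mu(x)$, we obtain
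\[
C_{m^*}(x)\subseteq C_{m_i}(x)\subseteq C_{\mu(x)}(x)\subseteq C_{m^*}(x).
\]
This proves \eqref{eq:exit}.

On $H\cap U$, each of the sections $u_1,\dots,u_k$ coincides locally with some $t_j$. Since $H\subseteq A_{m^*}$, the set of indices $l$ for which $u_l$ is above $m^*$ is locally constant there. By \eqref{eq:exit}, $\gamma$ coincides locally on $(H\setminus L)\cap U$ with one of the $u_l$.
\end{proof}

\section{A selection theorem for confluent projections}\label{sec:selection}

In this section we prove that $X$ is full if it is atriodic. We first enclose a given point in a continuum that can be cut off from the rest of $X$ along small exits. This is the only use of atriodicity.

\begin{lemma}\label{lem:enclose}
Let $X$ be nondegenerate and atriodic, and let $p\in X$. There are a proper subcontinuum $L\ni p$ and pairwise independent exits $H_1,\dots,H_e$ of $L$ with the following property. For all exits $H_i'\subseteq H_i$ of $L$ and every neighborhood $N$ of $L$, there is an open set $V$ with $\cl(V)\subseteq U\setminus L$ such that the component $M$ of $p$ in $X\setminus V$ satisfies
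\[
M\subseteq N\qquad\text{and}\qquad M\cap U\subseteq L\cup H_1'\cup\dots\cup H_e'.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L$ consist of the components of $p$ in the sets $X\setminus G$, where $G$ ranges over the nonempty open subsets of $U\setminus\{p\}$. This family is nonempty because $X$ has no isolated points, and its members are proper subcontinua. Choose $L\in\mathcal L$ and pairwise independent exits $H_1,\dots,H_e$ of $L$ so that $e$ is as large as possible among all members of $\mathcal L$. Such a choice exists because $e\le2$. Let $G$ be an open set that determines $L$.

Let $H_i'$ and $N$ be given. Put $V_n=\{x:d(x,X\setminus G)>1/n\}$, so that $\cl(V_n)\subseteq G\subseteq U\setminus L$. The components $M_n$ of $p$ in $X\setminus V_n$ decrease. Their intersection is a continuum between $L$ and $X\setminus G$, so it is $L$. Hence we can choose $n$ such that $V=V_n$ is nonempty, while $M=M_n$ is contained in $N$ and contains none of the $H_i'$.

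The set $P=M\cap(L\cup H_1'\cup\dots\cup H_e')$ is a continuum containing $L$. Let $L'$ be the component of $p$ in $P\cup(X\setminus U)$. The complement $U\setminus P$ of the latter set is open and contains $V$. Thus $L'\in\mathcal L$ and $P\subseteq L'\subseteq M$. In particular, each $H_i'$ is an exit of $L'$.

If $M\cap U\not\subseteq P$, then $M$ is also an exit of $L'$. The pairwise intersections of $M,H_1',\dots,H_e'$ lie in $P$, so these are $e+1$ pairwise independent exits of $L'$. This contradicts the choice of $e$.
\end{proof}

\begin{definition}
A \emph{patch} is a section $s$ over a closed set $Q\subseteq X$ such that $s(x)$ is occupied for every $x\in\partial Q$. It \emph{passes through} a sheet $c$ at $p$ if $p\in\inte(Q)$ and $s(p)=c$.
\end{definition}

Combining Lemma~\ref{lem:enclose} with the results of Section~\ref{sec:cuts}, we obtain enough patches.

\begin{proposition}\label{prop:patches}
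Let $X$ be nondegenerate and atriodic, and suppose that all its proper subcontinua are full. Then a patch passes through every occupied sheet.
\end{proposition}

\begin{proof}
Let $c$ be an occupied sheet at $p$, and take $L$ and $H_1,\dots,H_e$ from Lemma~\ref{lem:enclose}. Since $L$ is full, Lemma~\ref{lem:pattern} gives a closed neighborhood $N$ of $L$ and sections $t_1\le\dots\le t_r$ covering $Z_N$. Let $W$ be the component of $N$ containing $L$, and let $\gamma$ be the selection over $W$ determined by $p$ and $c$ in Definition~\ref{def:gamma}.

By Lemma~\ref{lem:helly}(2), each $H_i$ contains an exit of $L$ that lies in $N$, and hence in $W$. By Proposition~\ref{prop:exit}(1), it contains a uniform exit $H_i'$. Take $V$ and $M$ as in Lemma~\ref{lem:enclose}. Then $M\subseteq W$.

The closed set $D=M\cap\partial V$ is contained in $U\setminus L$. It is therefore the disjoint union of the closed sets $D\cap H_i'$, and it does not contain $p$. By Proposition~\ref{prop:exit}(2), $\gamma$ restricts to a section over $D\cup\{p\}$. Proposition~\ref{prop:interpolation} now gives a section $s$ over $M$ such that $s(p)=c$ and $s$ is occupied on $D$.

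Extend $s$ to an open neighborhood $N'$ of $M$. Let $E$ be the set of points of $N'\cap\partial V$ at which $s$ is occupied. Since $\partial V\subseteq U$, these are the points at which $s$ agrees with one of $u_1,\dots,u_k$. So $E$ is open in $\partial V$, and it contains $D$. Consequently,
\[
B=(X\setminus N')\cup(\partial V\setminus E)
\]
is closed and misses $M$. By Theorem~\ref{thm:standard}(1), some clopen subset $Q$ of $X\setminus V$ contains $M$ and misses $B$. Every point of $Q\setminus\cl(V)$ is an interior point of $Q$ in $X$. Thus $p\in\inte(Q)$ and $\partial Q\subseteq Q\cap\partial V\subseteq E$. So $s|_Q$ is a patch through $c$.
\end{proof}

The boundary condition on patches is exactly what is needed for the back condition of a bisimulation expansion.

\begin{proposition}\label{prop:glue}
If a patch passes through every occupied sheet, then $X$ is full.
\end{proposition}

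\begin{proof}
Let $c$ be an occupied sheet at $p$. By Lemma~\ref{lem:basic}(2) and the compactness of $Z$, there are finitely many patches $s_1,\dots,s_n$, over sets $Q_1,\dots,Q_n$, such that one of them passes through each occupied sheet. We may assume that $s_1$ passes through $c$.

Fix $j$ and $x\in Q_j$. There are an index $i$ and an open neighborhood $G\subseteq Q_i$ of $x$ such that $s_i=s_j$ on $G\cap Q_j$. Indeed, if $x\in\inte(Q_j)$, take $i=j$. Otherwise $s_j(x)$ is occupied, and we take a patch $s_i$ through it and apply Lemma~\ref{lem:basic}(1). These neighborhoods and $X\setminus Q_j$ form an open cover of $X$. Let $\delta>0$ be a Lebesgue number of all $n$ covers obtained in this way. Then:
\begin{itemize}
\item[$(*)$] if $T$ has diameter less than $\delta$ and meets $Q_j$, there is $i$ such that $T\subseteq Q_i$ and $s_i=s_j$ on $T\cap Q_j$.
\end{itemize}
Decreasing $\delta$, we may assume that the ball of radius $\delta$ about $p$ lies in $Q_1$.

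Let $\mathcal T$ be a finite cover of $X$ by open sets of diameter less than $\delta$ whose nerve is a tree. Consider the graph
\[
F=\{(T,j):T\in\mathcal T,\ T\subseteq Q_j\},
\]
in which $(T,j)$ and $(T',i)$ are adjacent if $T$ and $T'$ are adjacent and $s_j=s_i$ on $T\cap T'$. The first projection preserves adjacency, and it satisfies the back condition by $(*)$. Choose $T_0\in\mathcal T$ containing $p$. Then $(T_0,1)\in F$, and $F$ is a bisimulation expansion of the nerve.

By Lemma~\ref{lem:lift}, there are indices $j(T)$ with $T\subseteq Q_{j(T)}$ and $j(T_0)=1$ such that $s_{j(T)}=s_{j(T')}$ on $T\cap T'$ for all $T,T'\in\mathcal T$. The sections $s_{j(T)}|_T$ therefore combine into a section over $X$ whose value at $p$ is $c$.
\end{proof}

We have reached the main result of this section, which we state with all its hypotheses.

\begin{theorem}\label{thm:selection}
Let $X$ be an atriodic tree-like continuum, and let $Z\subseteq X\times\R$ be a compact set that projects onto $X$. The following are equivalent.
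\begin{enumerate}
\item The projection $Z\to X$ is confluent.
\item For every open $O\supseteq Z$ and every $(p,a)\in Z$, there is a map $g\colon X\to\R$ with $g(p)=a$ whose graph is contained in $O$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Fix $O$. By Lemma~\ref{lem:basic}(3), it suffices to show that $X$ is full. Suppose it is not. The intersection of a chain of subcontinua is a continuum, and each of its neighborhoods contains a member of the chain. By Lemma~\ref{lem:pattern}, if no member is full, then neither is the intersection. Zorn's lemma thus yields a minimal subcontinuum $K$ that is not full. Since singletons are full, $K$ is nondegenerate.

The continuum $K$ is atriodic and tree-like, and the projection $Z_K\to K$ is confluent. Replacing $X,Z,O$ by $K$, $Z_K$, and $O\cap(K\times\R)$ does not change the sheets at points of $K$ or the sections over subsets of $K$. So Propositions~\ref{prop:patches} and~\ref{prop:glue} apply to $K$, with $U$, interiors, and boundaries computed in $K$. They show that $K$ is full, a contradiction.

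(2)$\Rightarrow$(1). Let $K$ be a subcontinuum of $X$ and $z\in Z_K$. Choose maps $g_n$ whose graphs contain $z$ and lie within distance $1/n$ of $Z$. A subsequence of the graphs of $g_n|_K$ converges in the Hausdorff metric. Its limit is a continuum in $Z_K$ that contains $z$ and projects onto $K$.
\end{proof}

\section{Confluent images of chainable continua}\label{sec:main}

We now apply the selection theorem to Lelek's problem.

\begin{theorem}\label{thm:main}
If $Y$ is a chainable continuum and $f\colon Y\to X$ is confluent, then $X$ is chainable.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:atriodic}, $X$ is atriodic and tree-like. Let $\varepsilon>0$. Since $Y$ is chainable and $f$ is uniformly continuous, there is a map $h\colon Y\to[0,1]$ such that $h(y)=h(y')$ implies $d(f(y),f(y'))<\varepsilon$. By compactness, there is $\eta>0$ such that
\begin{equation}\label{eq:eta}
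|h(y)-h(y')|<2\eta\quad\text{implies}\quad d(f(y),f(y'))<\varepsilon.
\end{equation}

Put $Z=\{(f(y),h(y)):y\in Y\}$. The projection $Z\to X$ is confluent. Indeed, let $K$ be a subcontinuum of $X$ and $(f(y),h(y))\in Z_K$. The image under $(f,h)$ of the component of $y$ in $f^{-1}(K)$ is a continuum in $Z_K$ that contains this point and projects onto $K$.

Let $O$ be the set of pairs $(x,a)$ such that $d(x,f(y))<\varepsilon$ and $|a-h(y)|<\eta$ for some $y\in Y$. This is an open neighborhood of $Z$. By Theorem~\ref{thm:selection}, it contains the graph of a map $g\colon X\to\R$.

Suppose that $g(x)=g(x')$, and let $y$ and $y'$ witness that $(x,g(x))$ and $(x',g(x'))$ belong to $O$. Then $|h(y)-h(y')|<2\eta$, so $d(x,x')<3\varepsilon$ by \eqref{eq:eta}. Thus $g$ maps $X$ into a compact interval and its fibers have diameter at most $3\varepsilon$. As $\varepsilon$ was arbitrary, $X$ is chainable.
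\end{proof}

A continuum is \emph{hereditarily indecomposable} if any two subcontinua that meet are comparable under inclusion. Bing \cite{Bi51b} proved that, up to homeomorphism, the pseudo-arc is the only nondegenerate hereditarily indecomposable chainable continuum. Cook \cite{Co67} proved that every map from a continuum onto a hereditarily indecomposable continuum is confluent. With these two results, Theorem~\ref{thm:main} specializes as follows.

\begin{corollary}\label{cor:pseudoarc}
Let $X$ be a nondegenerate continuum.
\begin{enumerate}
\item If $X$ is hereditarily indecomposable and is a continuous image of a chainable continuum, then $X$ is a pseudo-arc.
\item If $X$ is a confluent image of the pseudo-arc, then $X$ is a pseudo-arc.
\end{enumerate}
\end{corollary}

\begin{proof}
(1). By Cook's theorem and Theorem~\ref{thm:main}, $X$ is chainable. Now apply Bing's characterization.

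(2). By confluence, two subcontinua of $X$ with a common point $x$ are the images of two subcontinua of the pseudo-arc through the same preimage of $x$. These are comparable, and so are their images. Hence $X$ is hereditarily indecomposable, and (1) applies.
\end{proof}

\begin{remark}
Oversteegen and Tymchatyn \cite{OT84} showed that every continuum of span zero is a continuous image of a chainable continuum. Corollary~\ref{cor:pseudoarc}(1) therefore contains the theorem of Hoehn and Oversteegen \cite{HO16} that a nondegenerate hereditarily indecomposable continuum of span zero is a pseudo-arc. Our proof does not use that theorem.
\end{remark}

\begin{remark}
We close with two directions that we leave open. In Lemma~\ref{lem:enclose} we needed only a finite bound on the number of pairwise independent exits of a subcontinuum. So Theorem~\ref{thm:selection} holds for every tree-like continuum with such a bound, but we do not know whether it holds for all tree-like continua. Also, the frame of cuts depends on the order of $\R$, and we do not know whether $\R$ can be replaced by an arbitrary finite tree.
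\end{remark}

\end{document}
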